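\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\epsilon}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Asymptotically stable falling clouds for the transport-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The transport-Stokes system governs a cloud of inertialess particles settling in an unbounded viscous fluid. We prove that it has asymptotically stable travelling waves. First we construct smooth toroidal waves with compact support, arbitrarily close in $L^1$ to the spherical drop of Hadamard and Rybczynski, and we show that they are spectrally stable. Secondly we prove that spectral stability implies nonlinear asymptotic stability, by phase mixing. The perturbations are small in a Gevrey class and supported in a toroidal shell, and they need have no symmetry. The perturbed cloud never sheds mass or breaks up, and its velocity converges at the rate $t^{-2}$ to that of a nearby travelling wave.
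\end{abstract}

\tableofcontents

\section{Introduction and earlier results}

This paper concerns the large-time behaviour of the system
\begin{equation}\label{TS}
\partial_t\rho+\div(\rho u)=0,\qquad -\Delta u+\nabla\pi=-\rho e_3,\qquad \div u=0\qquad\text{on }\R^+\times\R^3,
\end{equation}
with $u\to0$ at infinity. It is the mean-field model for sedimentation obtained in \cite{Hofer,Mecherbet}. Mecherbet and Sueur \cite{MS} proved that it is globally well posed in $L^1\cap L^p$ for $p\ge3$. Their stability estimates deteriorate at least exponentially in time, so they leave open what eventually happens to a cloud.

The characteristic function of a ball is a travelling wave, the Hadamard--Rybczynski drop, see \cite{Mecherbet2}. The question of which clouds fall steadily is raised in \cite{MS}. In experiments and particle simulations a nearly spherical cloud sheds a tail, becomes a torus and breaks up \cite{Machu,MNG}. The linearised dynamics of the drop was studied formally in \cite{KHA}. Bonnivard and Mecherbet \cite{BoM} proved that the drop is unstable if translations are not factored out, and observed the formation of a torus numerically. To our knowledge, no solution of \eqref{TS} with finite positive mass was known to be stable for all times.

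The known asymptotic stability results concern a background which fills the domain: a stable stratification \cite{DGL}, or an imposed Couette flow \cite{SZZ2,SZZ3}. The latter results, due to Sinambela, Zhao and Zi, are the closest to ours. They belong to the theory of nonlinear Landau and inviscid damping \cite{MV,BM,IJ,MZ}, which relies on the invariance of the equations under the background flow. A falling cloud has no such invariance. Moreover it generates its own flow, so the coupling is never weak. For the related problem of trapped equilibria in stellar dynamics, see \cite{HS} for linear damping and \cite{CL} for nonlinear phase mixing on long finite intervals.

\section{Statement of the main results}

We change the unit of time by a factor $15$ and write \eqref{TS} as
\begin{equation}\label{K}
\partial_t\rho+K\rho\cdot\nabla\rho=0,\qquad K\rho=\mathsf K*\rho,\qquad \mathsf K=\frac{15}{8\pi}(\nabla\partial_3-e_3\Delta)|x|.
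\end{equation}
A \emph{travelling wave} of speed $c$ is a density such that $(K\rho+ce_3)\cdot\nabla\rho=0$. The words \emph{even} and \emph{odd} refer to the reflection $\iota x=(x_1,x_2,-x_3)$. We denote by $B$ the unit ball and by $(r,\phi,x_3)$ the cylindrical coordinates. Throughout, $\kappa>0$ is a small absolute constant, and \emph{Gevrey} means Gevrey of order $1+\kappa$.

\subsection{Asymptotically stable clouds close to the ball}

\begin{thm}\label{main}
Let $\delta_0>0$, and let $\mathcal C$ be a compact subset of $B$ which avoids the vertical axis and the circle $\{r^2=1/2,\ x_3=0\}$. There exist a Gevrey travelling wave $\rho_*$, supported in a solid torus, with
$$0\le\rho_*\le1,\qquad \|\rho_*-1_B\|_{L^1}\le\delta_0,$$
and a compact toroidal shell $\Sigma$ whose interior contains $\mathcal C\cup\supp\nabla\rho_*$, with the following property.

For all $\varrho,\varepsilon>0$ there is $\varepsilon_1>0$ such that the following holds whenever
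$$\supp(\rho_0-\rho_*)\subset\Sigma,\qquad \|\partial^n(\rho_0-\rho_*)\|_{L^\infty}\le\varepsilon_1\varrho^{-|n|}(n!)^{1+\kappa}\quad\text{for all }n\in\mathbb N^3 .$$
Let $\rho$ be the solution of \eqref{K} with datum $\rho_0$, let $z(t)$ be the height of its centre of mass, and let $\tilde\rho(t)=\rho(t,\cdot+z(t)e_3)$. Then:
\begin{enumerate}
\item For all $t\ge0$, $\|\tilde\rho(t)-\rho_*\|_{L^\infty}\le\varepsilon$, and $\tilde\rho(t)-\rho_*$ is supported within distance $\varepsilon$ of $\Sigma$.
\item There is a travelling wave $\rho_\infty$, of speed $c_\infty$, such that $\|\rho_\infty-\rho_*\|_{C^2}\le\varepsilon$ and
$$\|\tilde\rho(t)-\rho_\infty\|_{H^{-2}(\R^3)}+\|K\tilde\rho(t)-K\rho_\infty\|_{L^2(\R^3)}+|z'(t)+c_\infty|\le\frac{\varepsilon}{(1+t)^2}.$$
\end{enumerate}
\end{thm}

Neither $\rho_0$ nor $\rho_\infty$ needs to be axisymmetric. The shell $\Sigma$ contains a neighbourhood of the surface of the cloud, and can be taken to contain all but an arbitrarily small part of its volume. Theorem \ref{main} follows from the two theorems below.

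\subsection{Spectral stability and nonlinear stability}

Let $I\subset(0,\infty)$ be a compact interval. Let $\A=I\times\mathbb T^2$, with coordinates $y=(v,\theta,\phi)$, and set $D=v\partial_\theta$. We write $\langle F\rangle$ for the mean in $\theta$, and $F_{\neq}=F-\langle F\rangle$.

\begin{defi}
A \emph{regular cloud} is a non-zero, non-negative, even, compactly supported Gevrey travelling wave $\rho_*$, of speed $c_*$, for which there is a Gevrey embedding $\Phi_*:\A\to\R^3$ such that
$$(K\rho_*+c_*e_3)\circ\Phi_*=D\Phi_*,\qquad \Phi_*(v,-\theta,\phi)=\iota\Phi_*(v,\theta,\phi),$$
and $\supp\nabla\rho_*$ lies in the interior of $\Sigma=\Phi_*(I_0\times\mathbb T^2)$, for a compact interval $I_0\subset\mathring I$.
\end{defi}

Here $D\Phi_*=v\partial_\theta\Phi_*$: the streamlines in the shell are closed, and their frequency $v$ is a coordinate. We fix $\A'=I'\times\mathbb T^2$ with $I_0\Subset I'\Subset I$. Perturbations of the density are always supported in $\A'$, and we identify objects on $\A$ with their images in $\R^3$.

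In the frame of the centre of mass the velocity is
\begin{equation}\label{frame}
K\rho+ce_3,\qquad c=-\frac1{\mathsf M}\int\rho\,K_3\rho,
\end{equation}
where $\mathsf M$ is the conserved mass. The linearised operator is
$$L=-D+\mathcal K,\qquad \mathcal Kg=-\Big(Kg-\frac{2e_3}{\mathsf M}\int g\,K_3\rho_*\Big)\cdot\nabla\rho_* .$$
It exchanges even and odd functions and annihilates the derivatives $\partial_j\rho_*$. For imaginary $\lambda\ne0$, the operator $(\lambda+D)^{-1}$ is the limit from $\Re\lambda>0$, see Lemma \ref{LAP}.

\begin{defi}
A regular cloud is \emph{spectrally stable} if:
\begin{itemize}
\item[\rm(S1)] for $\Re\lambda\ge0$, $\lambda\ne0$, the equation $F=\mathcal K(\lambda+D)^{-1}F$ has no non-zero solution in $H^1$;
\item[\rm(S2)] every smooth odd $g$ with $L^2g\in\mathbb C\,\partial_3\rho_*$ belongs to $\mathbb C\,\partial_3\rho_*$.
\end{itemize}
\end{defi}

\begin{thm}\label{spectral}
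For $\delta_0$ and $\mathcal C$ as in Theorem \ref{main}, there is a spectrally stable regular cloud, supported in a solid torus, with $0\le\rho_*\le1$, $\|\rho_*-1_B\|_{L^1}\le\delta_0$ and $\mathcal C\subset\mathring\Sigma$.
\end{thm}

\begin{thm}\label{nonlinear}
Every spectrally stable regular cloud has the stability property stated in Theorem \ref{main}.
\end{thm}

Theorem \ref{spectral} is proved in Section \ref{secS}. We place the density gradient on streamlines which are very close to the sphere and to the axis, and whose periods vary by a factor $4$. The spectral problem then reduces to a three-term recurrence on the sphere and two scalar dispersion relations. The expansion of the linearised drop in spherical harmonics goes back to \cite{KHA}.

Theorem \ref{nonlinear} is proved in Section \ref{secN}. The operator $K$ couples all the modes in $\theta$. It therefore creates all the oscillations $e^{i(l\theta-ktv)}$, on which the usual field $\partial_v+t\partial_\theta$ (see \cite{WZZ,CL}) is large. We measure regularity instead with the scaling field $t\partial_t-v\partial_v$, which annihilates them. From earlier work we take the use of coordinates adapted to the solution \cite{BM} and of generating series with shrinking radius \cite{MV,GNR}.

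\subsection{A few open questions}
\begin{itemize}
\item The threshold $\varepsilon_1$ depends on the cloud, so Theorem \ref{main} does not decide whether the ball itself is stable in $L^1$ modulo translations.
\item Can one allow perturbations on the circle of stagnation points, and what is the optimal Gevrey order?
\item How long does a cloud of $N$ particles drawn from $\rho_*$ survive?
\end{itemize}

\section{A few preliminary reminders}

\subsection{The Stokes operator in a chart}

The kernel $\mathsf K$ is homogeneous of degree $-1$ and satisfies $\mathsf K(-x)=\mathsf K(x)$. Its symbol is $-15|\xi|^{-2}\Pi_\xi e_3$, where $\Pi_\xi$ is the projection on $\xi^\perp$. We call a vector field \emph{reversible} if $X\circ\iota=-\iota X$. This is the case for $e_3$, for $D$, and for $K\rho$ when $\rho$ is even. When $\rho$ is odd, $K\rho$ commutes with $\iota$.

Let $f_*=\rho_*\circ\Phi_*$. A chart $\Phi$ close to $\Phi_*$ and a function $f=f_*+h$ define a density $f\circ\Phi^{-1}$, extended by constants. We denote by $U(\Phi,f)$ the pull-back to $\A$ of its velocity \eqref{frame}. We fix $p=10^4$.

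\begin{lemme}\label{pdo}
There is an absolute integer $j_0$ such that
$$U(\Phi,f_*+h)=U_0+U_1h+U_2(h,h),$$
where the $U_i$ are bounded holomorphic functions of $\Phi$ in a complex $C^{j_0}$ neighbourhood of $\Phi_*$, with values in the following spaces:
\begin{itemize}
\item $U_0\in C^3$;
\item $U_1$ maps $W^{s,q}$ to $W^{s+2,q}$, for $-2\le s\le0$ and $q\in\{2,p\}$;
\item $U_2$ maps $H^{-1}\times H^{-1}$ and $L^2\times H^{-2}$ to $C^3$.
\end{itemize}
In the same sense, with $\mathbf k=15|\nabla v|^{-2}\Pi_{\nabla v}e_3$,
\begin{equation}\label{symbol}
\|\partial_v^2U_1h-\mathbf kh\|_{W^{1,p}}\le C\|(h,\partial_\theta h,\partial_\phi h)\|_{L^p}.
\end{equation}
If $\Phi$ has the symmetry of $\Phi_*$, then $\mathbf k$ is reversible.
\end{lemme}

\begin{proof}
By \eqref{K}, both $K\rho$ and $\int\rho K_3\rho$ can be expressed through $\nabla\rho$. They are thus integrals over $\A'$ whose kernels are derivatives of $(x\cdot x)^{1/2}$, evaluated at $x=\Phi(y)-\Phi(y')$. These kernels are holomorphic in $\Phi$, since $\Phi_*$ is bi-Lipschitz. Near the diagonal, $\Phi(y)-\Phi(y')$ is a smooth matrix applied to $y-y'$. So $U_1$ is a classical pseudodifferential operator of order $-2$, whose norms involve finitely many derivatives of $\Phi$, see \cite{Taylor}.

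The principal symbol of $\partial_v^2U_1$ equals $\mathbf k$ when $\xi_\theta=\xi_\phi=0$. Hence it differs from $\mathbf k$ by $\xi_\theta a_1+\xi_\phi a_2$, with $a_1,a_2$ of degree $-1$. This gives \eqref{symbol}. The last assertion holds because $v$ is even.
\end{proof}

\subsection{Resolvents and singular integrals}

\begin{lemme}\label{LAP}
For $\Re\lambda\ge0$ and $|\lambda|\ge\lambda_0>0$, the operator $(\lambda+D)^{-1}$ is uniformly bounded from $H^{3/4}$ to $H^{-3/4}$. As an operator from $H^1$ to $H^{-1}$, it is norm continuous in $\lambda$ and tends to $0$ as $|\lambda|\to\infty$.
\end{lemme}

\begin{proof}
The mode $0$ in $\theta$ is divided by $\lambda$. On the mode $k\ne0$, the pairing of $e^{-tD}F$ with $G$ is the Fourier transform in $v$ of $\int F_k\bar G_k\,d\phi$, evaluated at $kt$. Since $H^{3/4}(\R)$ is an algebra of functions with integrable Fourier transform, the sum of these pairings has norm at most $C\|F\|_{H^{3/4}}\|G\|_{H^{3/4}}$ in $L^1(dt)$. We conclude by the Riemann--Lebesgue lemma and Rellich's theorem.
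\end{proof}

We shall use two more classical facts. First, let $0<\gamma<1$ and let $a\in C^\gamma$ be supported in $[1/2,5]$. The integrals below are continuous in $\{\Re z\ge0,\ z\ne0\}$, and
\begin{equation}\label{plemelj}
\Big|\int\frac{a(s)\,ds}{e^{zs}\pm1}\Big|\le C|z|^{-\gamma}\|a\|_{C^\gamma}\qquad\text{for }|z|\ge1 .
\end{equation}
For imaginary $z$ this follows from Plemelj's formula on each period, over which the kernel has mean zero. The general case follows by the Phragm\'en--Lindel\"of principle.

The second fact is the quantitative form of the Gearhart--Pr\"uss theorem, which is what the proof in \cite[Chapter V]{EN} gives. Suppose that, in a Hilbert space, $\|e^{tA}\|\le C_0e^{C_0t}$, and that $\|(\lambda-A)^{-1}\|\le C_1$ for $\Re\lambda\ge\nu\in(0,1)$. Then
\begin{equation}\label{GP}
\|e^{tA}\|\le C(C_0)(1+C_1)^2e^{\nu t}.
\end{equation}

\section{Proof of Theorem \ref{spectral}}\label{secS}

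In this section $\delta$ is small, $\Lambda=\log(1/\delta)$, and $c>0$ is an absolute exponent which may decrease from line to line.

For axisymmetric $\rho$, the field $W=K\rho+4e_3$ has components $W_r=\partial_3\psi/r$ and $W_3=-\partial_r\psi/r$, where
$$\psi=r^2G,\qquad G=\mathcal G\rho-2,\qquad \mathcal G\rho(x)=-\int_0^1s\,K_3\rho(sx_1,sx_2,x_3)\,ds .$$
For $\rho=1_B$ one finds $G_B=\frac12(1-|x|^2)$ in $B$, and $G_B=\frac5{2|x|}-\frac1{2|x|^3}-2$ outside. The trajectories of $W_B$ on the sphere $\mathbb S$ and on the vertical diameter are
$$X(\tau,\phi)=\Big(\frac{\cos\phi}{\cosh\tau},\frac{\sin\phi}{\cosh\tau},\tanh\tau\Big)\qquad\text{and}\qquad-\tanh\tau\;e_3 .$$

\subsection{The linearised equation on the sphere}

The transpose of the linearised operator at the ball is
$$L_B^*\varphi=W_B\cdot\nabla\varphi+\int_B\mathsf K(\cdot-x')\cdot\nabla\varphi(x')\,dx'.$$
For $x,x'\in\mathbb S$ we have $\mathsf K(x-x')\cdot x'=-\frac{15}{16\pi}(3x_3'-x_3)/|x-x'|$. Therefore, on $\mathbb S$,
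$$L_B^*\varphi=\nabla_{\mathbb S}x_3\cdot\nabla_{\mathbb S}\varphi-\tfrac{15}4\big(3\mathcal S(x_3\varphi)-x_3\mathcal S\varphi\big),$$
where the single layer operator $\mathcal S$ divides the spherical harmonics of degree $l$ by $2l+1$.

\begin{lemme}\label{sphere}
Let $\Re\lambda\ge0$. Let $\eta$ be a distribution on $\mathbb S$, proportional to $e^{im\phi}$, which vanishes on $(\lambda-L_B^*)\varphi$ for all spherical harmonics $\varphi$ of degree at least $2$. Let $\eta'$ be its projection on the degrees at least $2$, and let $\mu_l=\eta\big((x_3+ix_1)^l\big)$.
\begin{itemize}
\item[\rm(a)] If $\mu_{l+1}-\mu_l\to0$, for instance if $\eta\in L^1(\mathbb S)$, then $\eta'=0$.
\item[\rm(b)] If $\lambda=0$, then $\eta'$ is either even or odd.
\end{itemize}
\end{lemme}

\begin{proof}
The relevant Fourier coefficient in $\phi$ of $(x_3+ix_1)^l$ is a fixed multiple of $p_l=\frac{l!}{(l+|m|)!}P_l^{|m|}(x_3)$. With $A_l=\frac{(l+1)^2-m^2}{(l+1)(2l+1)}$ and $B_l=\frac l{2l+1}$, the Legendre relations read
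$$x_3p_l=A_lp_{l+1}+B_lp_{l-1},\qquad(1-x_3^2)p_l'=-lA_lp_{l+1}+(l+1)B_lp_{l-1}.$$
For $l\ge l_0=\max(2,|m|)$ we obtain $\lambda\mu_l=\beta_l\mu_{l-1}-\alpha_l\mu_{l+1}$, where
$$\alpha_l=lA_l\Big(1+\frac{15}{(2l+1)(2l+3)}\Big),\qquad\beta_l=(l+1)B_l\Big(1-\frac{15}{4l^2-1}\Big).$$
Since $\beta_{l_0}\mu_{l_0-1}=0$, the sequence is determined by $\mu_{l_0}$. If $\lambda=0$, only the degrees $l\equiv l_0$ modulo $2$ occur. This proves (b).

Suppose $\mu_{l_0}\ne0$. We have $\alpha_l,\beta_{l+1}>0$ for $l\ge l_0$, so there are $w_l>0$ with $w_l\alpha_l=w_{l+1}\beta_{l+1}$. Then
$$\Re\lambda\sum_{j=l_0}^lw_j|\mu_j|^2=-w_l\alpha_l\Re(\mu_{l+1}\bar\mu_l).$$
Hence $d_l=\mu_{l+1}-\mu_l$ satisfies $|d_l|^2\ge|\mu_l|^2+|\mu_{l+1}|^2>0$. Moreover $\alpha_l=l/2+O(1)$ and $\beta_l/\alpha_l=1+O(l^{-2})$, so that
$$d_l+d_{l-1}=-\frac{2\lambda}l\mu_l+O(l^{-2})|d_{l-1}| .$$
Subtracting two consecutive relations gives $d_{l+1}=(1+2\lambda/l+O(l^{-2}))\,d_{l-1}$. Since $|1+2\lambda/l|\ge1$, the sequence $d_l$ does not tend to $0$. This proves (a).
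\end{proof}

\subsection{Construction of the cloud}

We fix a Gevrey probability density $\mathfrak m$ on $\R$, positive exactly on $(1,4)$, such that $\int\cot(\pi s/4)\,\mathfrak m(s)\,ds>0$. It suffices to put most of its mass near $s=1$.

\begin{lemme}\label{disp}
The integrals $\int\tanh(zs/4)\,\mathfrak m\,ds$ and $\int\coth(zs/2)\,\mathfrak m\,ds$ do not vanish for $\Re z\ge0$, $z\ne0$.
\end{lemme}

\begin{proof}
Their real parts are positive if $\Re z>0$. If $z=iy$ with $|y|>\pi/2$, both integrands have a pole in $(1,4)$, and the real parts are still positive by Plemelj's formula. If $0<|y|\le\pi/2$, then $\tan(|y|s/4)>0$ and $\cot(|y|s/2)\ge\cot(\pi s/4)$ on $(1,4)$.
\end{proof}

Let $\mathsf F(\psi)=\int_{\log(1/\psi)/\Lambda}^\infty\mathfrak m$ for $\psi>0$, and $\mathsf F(\psi)=0$ for $\psi\le0$. It increases from $0$ at $\psi=\delta^4$ to $1$ at $\psi=\delta$.

\begin{lemme}\label{exist}
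For small $\delta$ there is an even axisymmetric Gevrey travelling wave $\rho_*=\mathsf F(\psi)$, of speed $4$, which equals $1_B$ outside a $\delta^c$-neighbourhood of $\mathbb S$ and of the vertical diameter. Moreover
\begin{equation}\label{close}
\|G-G_B\|_{C^{1,1/4}}+\|W-W_B\|_{C^{1,1/4}}\le\delta^c,\qquad\|\nabla^2G\|_{L^\infty}\le C\Lambda .
\end{equation}
\end{lemme}

\begin{proof}
We seek $G=G_B+g$, with $g$ even and axisymmetric in $C^{1/2}(2\bar B)$. The equation is
$$g-\mathcal G(g\,d\mathbb S)=\mathcal N(g):=\mathcal G\big(\mathsf F(r^2(G_B+g))-1_B-g\,d\mathbb S\big).$$
The left-hand side is a compact perturbation of the identity. If it vanishes, then $r^2g$ is the stream function of $K(g\,d\mathbb S)$. On $\mathbb S$ this gives $\div_{\mathbb S}(gW_B)=K(g\,d\mathbb S)\cdot x$, which means that $g\,d\mathbb S$ vanishes on the range of $L_B^*$. By Lemma \ref{sphere}(a) and evenness, $g$ is constant on $\mathbb S$. This constant is zero, because $L_B^*x_3$ has mean $-8/3$. Hence $g=0$, and the left-hand side is invertible.

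Let $\|g\|_{C^{1/2}}\le d:=\delta^{1/8}$. The cylinder $\{r\le\delta^{1/4}\}$ contributes $O(\delta^{1/4})$ to $\mathcal N(g)$, since $K$ maps compactly supported $L^2$ functions to $C^{1/2}$. Up to this error, $\mathsf F(r^2(G_B+g))-1_B$ is bounded by $1$ and supported within $Cd$ of $\mathbb S$, and its mass on the ray through $\hat x\in\mathbb S$ is $g(\hat x)+O(d^{3/2})$. We project this mass on $\mathbb S$. A H\"older quotient of $\mathsf K(x-x')$, of order $1/2$ in $x$ and $1/4$ in $x'$, has a singularity of order $7/4$, which is integrable on $\mathbb S$. Hence $\|\mathcal N(g)\|_{C^{1/2}}\le Cd^{5/4}$. Schauder's theorem, in the uniform topology, gives a solution.

The first bound in \eqref{close} follows from $\|\rho_*-1_B\|_{L^4}\le\delta^c$. The second is the logarithmic estimate for singular integrals. In $\{r>0\}$ we have the semilinear elliptic equation $(\partial_r^2-r^{-1}\partial_r+\partial_3^2)^2\psi=-15\,r\partial_r\mathsf F(\psi)$. Solutions of elliptic equations with Gevrey nonlinearity are Gevrey \cite{Friedman}.
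\end{proof}

\subsection{The period function}

Fix $\psi_1$ with $\max_{\mathcal C}\psi_B<\psi_1<\max\psi_B=1/8$. By \eqref{close}, the streamlines with $0<\psi\le\psi_1$ are closed. Let $T$ be their period and $\varsigma=\log(1/\psi)$.

Near the north pole, $(r,G)$ are coordinates and $\dot r=-ar$, with $a=-\partial_3G$. The time spent in a small fixed box $\{r,G\le r_0\}$ is
$$\int_{\psi^{1/3}}^{r_0}\frac{dr}{r\,a(r,\psi/r^2)}+\int_{\psi^{1/3}}^{r_0}\frac{dG}{2G\,a(\sqrt{\psi/G},G)} .$$
By \eqref{close}, its derivative in $\varsigma$ is $\frac12+O(\delta^c+\psi^{1/3}\Lambda)$. The south pole gives the same, and the two remaining arcs give $O(\psi^{1/2}\Lambda)$. Thus
\begin{equation}\label{period}
dT/d\varsigma=1+O(\delta^c+\psi^{1/3}\Lambda).
\end{equation}

For the ball, the same computation gives $dT/d\varsigma\to1$ as $\psi\to0$. We also have, for the ball,
$$T=\int_0^\pi\Big(\tfrac12+\sqrt{\tfrac14-2\psi}\,\cos s\Big)^{-1/2}ds,$$
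so that $dT/d\varsigma>0$ by convexity. In the region $\psi\ge\Lambda^{-4}$, the function $\psi-\psi_B$ is $O(\delta^c)$ in $C^3$, because this region is far from $\supp(\rho_*-1_B)$. With \eqref{period}, this shows that $dT/d\varsigma>0$ on $(0,\psi_1]$ for the cloud as well.

Let $\tau$ be the time elapsed since the upward crossing of $\{x_3=0\}$. The coordinates $v=2\pi/T$, $\theta=v\tau$, $\phi$ make $\rho_*$ a regular cloud, and we can choose $\Sigma$ with $\mathcal C\subset\mathring\Sigma$.

We parametrise $\supp\nabla\rho_*$ by $x(\tau,\phi,T)$. Then $dx=d\psi\,d\tau\,d\phi$, and $\iota$ acts by $\tau\mapsto-\tau$. This parametrisation and its inverse have Lipschitz constants at most $\delta^{-C}$, and $|d^2T/d\varsigma^2|\le\delta^{-C}$. By \eqref{period} and interpolation, the density of $T/\Lambda$ under the probability measure $d\mathsf F$ converges to $\mathfrak m$ in $C^\gamma$, for small $\gamma$. Finally, for $|\tau|\le T/4$,
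\begin{equation}\label{arcs}
x(\tau,\phi,T)=X(\tau,\phi)+O(\delta^c),\qquad x(T/2+\tau,\phi,T)=-\tanh\tau\;e_3+O(\delta^c).
\end{equation}
Indeed, Gronwall's lemma gives this as long as $|\tau|$ is below a small multiple of $\Lambda$. In the remaining intervals the point stays $\delta^c$-close to a pole, because $r$ and $G$ are monotone there.

\subsection{Reduction of the spectral problem}

Suppose that (S1) or (S2) fails along a sequence $\delta\to0$. By rotation invariance we may take the offending function proportional to $e^{im\phi}$. Let $\mathsf N$ be the span of the $\partial_j\rho_*$.
\begin{itemize}
\item If (S1) fails, put $g=(\lambda+D)^{-1}F$. By Lemma \ref{LAP}, $Kg$ is in $H^{5/4}$ of the meridian plane, hence H\"older continuous.
\item If (S2) fails for $g_1$, put $g=Lg_1+\lambda g_1$, where $\lambda>0$ is as small as we wish in terms of $\delta$. Then $(\lambda-L)g\in\lambda g_{\rm odd}+\mathsf N$. The equations for $DLg_1$, $\langle Lg_1\rangle$ and $Dg_1$ show that $g$ is a smooth multiple of $\mathsf F'(\psi)$.
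\end{itemize}
In both cases $g\notin\mathsf N$ and $\int g=0$. We subtract an element of $\mathsf N$ so that $\int xg=0$. The equation then holds modulo $\mathsf N$, and testing it against $x$ identifies the element of $\mathsf N$. With $g=\mathsf F'(\psi)q$ we get
\begin{equation}\label{qh}
(\lambda+\partial_\tau)q=\mathsf h,\qquad\mathsf h(x)=\int k(x,x')g(x')\,dx',
\end{equation}
where $k(x,x')=-\nabla\psi(x)\cdot\big(\mathsf K(x-x')-\frac2{\mathsf M}K\rho_*(x')\big)$. In the second case $\mathsf h$ contains the additional odd term $\lambda q_{\rm odd}$. We denote by $k_B$ the same kernel for the ball.

Let $z=\lambda\Lambda$. For small absolute $c_0,\gamma>0$, let
$$H=\sup_\tau e^{c_0|\tau|}\|\mathsf h(\tau,\phi,\cdot)\|_{C^\gamma(T\ge2|\tau|)} .$$
If $\Re\lambda\le c_0/2$, the periodic solution of \eqref{qh} is, for $0<\pm\tau\le T/2$,
\begin{equation}\label{qform}
q=q^\flat+\frac{Me^{im\phi}}2\Big(\coth\frac{\lambda T}2\pm1\Big)e^{-\lambda\tau},
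\end{equation}
where
$$q^\flat=\int_{\pm T/2}^\tau e^{\lambda(s-\tau)}\mathsf h\,ds,\qquad M(T)e^{im\phi}=\int_{-T/2}^{T/2}e^{\lambda s}\mathsf h\,ds.$$
If $\Re\lambda>c_0/2$ we set $M=0$ and $q^\flat=q$. In all cases $|q^\flat|\le CHe^{-c_0|\tau|/4}$. Let
$$A=\sup|M|/|z|\quad\text{if }m\ne0,\qquad A=\sup|M|/|\lambda|\quad\text{if }m=0 .$$
We normalise $g$ by $H+A=1$. In the second case we choose $\lambda$ so that the additional term is $O(\delta)$ in the norm defining $H$.

For a test function $\varphi$, write $\varphi_\pm=\varphi(\pm e_3)$ and $\varphi^\circ=\varphi\circ X-\varphi_{\sgn\tau}$. Inserting \eqref{arcs} and \eqref{qform} in $\int g\varphi$ leads to the two functionals
\begin{align*}
\eta_\delta(\varphi)&=\iint\Big\{\int q^\flat\,\varphi\circ X\,d\tau+\frac{Me^{im\phi}}2\int_\R\Big(\coth\frac{\lambda T}2+\sgn\tau\Big)e^{-\lambda\tau}\varphi^\circ\,d\tau\\
&\hspace{3cm}+\frac{Me^{im\phi}}{2\lambda}\sum_\pm\Big(1\pm\tanh\frac{\lambda T}4\Big)\varphi_\pm\Big\}\,d\phi\,d\mathsf F,\\
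\omega_\delta(\varphi)&=\iint\frac{Me^{im\phi}\,d\phi\,d\mathsf F}{2\sinh(\lambda T/2)}\ \int_\R e^{-\lambda\tau}\big(\varphi(-\tanh\tau\,e_3)-\varphi_{-\sgn\tau}\big)\,d\tau .
\end{align*}
The last term of $\eta_\delta$ consists of point masses at the poles. These masses and $\omega_\delta$ vanish unless $m=0$.

\begin{lemme}\label{approx}
We have $\int g\varphi=(\eta_\delta+\omega_\delta)(\varphi)+O(\delta^c\|\varphi\|_{C^1})$ and, in the norm defining $H$,
\begin{equation}\label{happrox}
\mathsf h(\tau,\phi,T)=(\eta_\delta+\omega_\delta)\big(k_B(X(\tau,\phi),\cdot)\big)+O(\delta^c).
\end{equation}
In particular $M$ is constant up to $O(\delta^c)$ in $C^\gamma$. If $|z|\le1$, the errors for odd $\varphi$ and for the even part of $\mathsf h$ carry the additional factor $\sup|q_{\rm odd}|+\sup|M|$.
\end{lemme}

\begin{proof}
Let $d$ be the distance from $x$ to the two stagnation points on the axis, so that $|\nabla\psi|=r|W|\le Crd$. If $x'$ is at meridian distance $\ell$ from $x$, then $\int|x-x'|^{-1}d\phi'\le C(r+\ell)^{-1}\log(2+r/\ell)$. A streamline spends a time $O(\ell/d)$ within meridian distance $\ell\le d/2$ of $x$, and its period is $O(\Lambda)$. Therefore
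$$\iint|k(x,x')|\,d\tau'd\phi'\le C\Lambda r .$$
The same bound holds for $k_B$ on the limit curves in \eqref{arcs}.

Let $c_1>0$ be small. For $r\le\delta^{c_1}$ we use this bound. For $r\ge\delta^{c_1}$ we remove the set $|x-x'|\le\delta^{4c_1}$, and use \eqref{close} and \eqref{arcs} elsewhere. In both cases the difference between $k$ and $k_B$ is $O(\delta^c)$ in $L^1(d\tau'd\phi')$, on each of the two arcs in \eqref{arcs}. This difference is also $O(\delta^{-C})$ in $C^{1/2}_{T,T'}(L^1)$. By interpolation it is $O(\delta^c)$ in $C^{2\gamma}_{T,T'}(L^1)$ for small $\gamma$.

We now integrate against \eqref{qform}. For $|z|\le1$ the function $q$ is bounded. For $|z|\ge1$ we use \eqref{plemelj}, which costs a power of $\Lambda$. The weights cost $\delta^{-Cc_0}$, and we choose $c_0$ accordingly. Finally, extending the integrals in $\tau'$ to $\R$, and moving the contribution of $q^\flat$ from the second arc to $\mathbb S$, costs $O(\delta^c)$ by exponential decay. This proves \eqref{happrox}.

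The case of a $C^1$ test function is the same, with no singularity. For the last assertion, apply the argument to $q_{\rm odd}$, which generates the even part of $\mathsf h$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{spectral}}

Let $\mathcal X$ be the completion of $C^\infty(\mathbb S)$ for the norm $|\varphi_+|+|\varphi_-|+\iint e^{c_0|\tau|}|\varphi^\circ|\,d\tau d\phi$. By \eqref{plemelj} and the normalisation, $\eta_\delta$ is bounded in $\mathcal X'$, and the first factor in $\omega_\delta$ tends to $0$. We extract a weak-$*$ limit $\eta$ of $\eta_\delta$, as well as limits, possibly infinite, of $\lambda$, $z$ and $m$.

The map $(\tau,\phi)\mapsto k_B(X(\tau,\phi),\cdot)\in\mathcal X$ is continuous and is $O(e^{-|\tau|/2})$. After multiplication by $e^{c_0|\tau|}$ its range is thus relatively compact. So \eqref{happrox} gives
\begin{equation}\label{compact}
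\eta=0\quad\Longrightarrow\quad H\to0 .
\end{equation}
We test the equation for $g$ against smooth functions and use Lemma \ref{approx}. If $|\lambda|\to\infty$ or $|m|\to\infty$, we get $\eta=0$. Otherwise $\eta$ satisfies the hypothesis of Lemma \ref{sphere}, and $\eta=\eta'$ because $\int g=\int xg=0$. We distinguish three cases.

\subsubsection*{Case where $|z|\to\infty$.}
By \eqref{plemelj}, the averages of $\coth$ and $\tanh$ tend to $1$. So $\eta$ has no mass at the south pole, and its density with respect to $d\tau d\phi$ is integrable for $\tau<0$ and bounded for $\tau>0$. On $\mathbb S$, the functions $(x_3+ix_1)^{l+1}-(x_3+ix_1)^l$ are bounded by $|x-e_3|$ and tend to $0$ almost everywhere. By dominated convergence and Lemma \ref{sphere}(a), $\eta=0$.

Hence $H\to0$ and $M\to0$. When $m=0$, the mass at the north pole, which is asymptotic to $2\pi M/\lambda$, must then tend to $0$ as well. So $A\to0$, a contradiction.

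\subsubsection*{Case where $z$ has a finite non-zero limit.}
Here $\lambda\to0$. If $m\ne0$, the density of $\eta$ tends, as $\tau\to\pm\infty$, to
$$\tfrac12e^{im\phi}(\lim M)\Big(\int\coth(zs/2)\,\mathfrak m\,ds\pm1\Big).$$
If $m=0$, then $\eta$ is an integrable function plus the masses
$$\pi\lim(M/\lambda)\Big(1\pm\int\tanh(zs/4)\,\mathfrak m\,ds\Big)$$
at the poles. By Lemma \ref{sphere}(b), $\eta$ is even or odd. By Lemma \ref{disp}, this forces $A\to0$. Then $\eta\in L^1$, so $\eta=0$ and $H\to0$, a contradiction.

\subsubsection*{Case where $z\to0$.}
If $A\to0$ we conclude as above, so we may assume that $A$ is bounded below. Let $H'$ be the norm of the even part of $\mathsf h$, and let $E=H'+|z|$.

The odd part of $q^\flat$ is $O(Ee^{-c_0|\tau|/4})$. The odd part of the second term in \eqref{qform} is, for $\tau>0$,
$$\frac{Me^{im\phi}}2\,\frac{\sinh\lambda(T/2-\tau)}{\sinh(\lambda T/2)},$$
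and $|M|\le|z|$. So the odd part of $\eta_\delta/E$ is bounded in $\mathcal X'$, and that of $\omega_\delta/E$ tends to $0$. Let $\eta_o$ be a limit of the former. We test the equation against even functions and divide by $E$. Since $\lambda/E\to0$, the limit $\eta_o$ satisfies the hypothesis of Lemma \ref{sphere} with $\lambda=0$. As in \eqref{compact}, $\eta_o=0$ implies $H'/E\to0$.

If $|z|/E\to0$, then $\eta_o\in L^1$, so $\eta_o=0$ and $H'/E\to0$, which is absurd. Hence $E\le C|z|$. The odd part of $\mathsf h$ contributes only $O(\lambda)$ to $M$. By Lemma \ref{approx}, $M$ is therefore constant up to $O(\delta^c|z|)$, which is $o(\sup|M|)$. Consequently:
\begin{itemize}
\item If $|m|\to\infty$, then $\eta_o=0$. So $|M|\le C(H'+|\lambda|)=o(|z|)$ and $A\to0$, which was excluded.
\item If $m=0$, then $\eta$ has equal non-zero masses at the poles, and $\eta_o$ has opposite non-zero masses.
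\item If $m\ne0$ is fixed, the density of $\eta$ has equal non-zero limits as $\tau\to\pm\infty$, and that of $\eta_o$ has opposite non-zero limits.
\end{itemize}
In the last two cases Lemma \ref{sphere}(b) shows that $\eta$ is even, and then $\eta+\eta_o$ is neither even nor odd. This contradicts the same lemma and concludes the proof of Theorem \ref{spectral}. \qed

\section{Proof of Theorem \ref{nonlinear}}\label{secN}

The solution is global and has a Lipschitz velocity \cite{MS}, so it remains smooth. We start the clock at $t=1$. We work in the frame \eqref{frame}, translated by $O(\varepsilon_1)$ so that $\int x_3\rho=0$ for all times.

Let $\alpha=1/100$. The constants are chosen in the following order: $\kappa$ small, $J$ large, $R_0$ large, $\eps$ small, $T_0$ large, $\varepsilon_1$ small. Implicit constants do not depend on the last three. We write $t^{a+}$ for $t^{a+C\kappa}$, where $C$ is absolute and $C\kappa\le\alpha/100$.

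\subsection{Generating series}

For $\sigma\in\R^4$ let
$$\Gamma_\sigma(t,v,\theta,\phi)=\Big((1+\sigma_1)t+\sigma_2,\ \frac v{1+\sigma_1},\ \theta+\sigma_3,\ \phi+\sigma_4\Big).$$
For a smooth function $F(t,y)$, we denote by $F_n$, $n\in\mathbb N^4$, the Taylor coefficients of $F\circ\Gamma_\sigma$ at $\sigma=0$. The letter $Z$ stands for any of the fields $S=t\partial_t-v\partial_v$, $\partial_t$, $\partial_\theta$, $\partial_\phi$. Both $ZF_n$ and $(ZF)_n$ are sums of at most three coefficients of order $|n|$ or $|n|+1$, with factors at most $|n|+1$. Moreover
\begin{equation}\label{comm}
(\partial_t+D)(F\circ\Gamma_\sigma)=(1+\sigma_1)\big((\partial_t+D)F\big)\circ\Gamma_\sigma,\qquad v\partial_v=t\partial_t-S .
\end{equation}
With $a_n(t)=(R_0t^\kappa)^{-|n|}(|n|!)^{-\kappa}$ and $N=t^{1-\alpha}$, we set
$$|F|_X=\sum_ne^{-\kappa(|n|-N)_+/2}\,a_n\|F_n\|_X,\qquad[F]_s=\sum_n2^{-(N-|n|)_+}\,a_n\|F_n\|_{H^s}.$$
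The first norm measures the orders below $N$, and the second those above $N$. We also set
$$\|F\|_s=\sum_{|j|\le9}|Z^jF|_{W^{s,p}},\qquad\|F\|_\infty=\sum_{|j|\le9}|Z^jF|_{L^\infty}.$$
We shall use four properties.

\begin{itemize}
\item[(N1)] The weights $a_n$, and those of $|\cdot|$, are submultiplicative. Hence bilinear estimates extend to these norms. So does composition with a bounded holomorphic map, provided the argument is close to its base point in the norm. Interpolation inequalities extend by H\"older's inequality. Since $U$ is invariant under changes of coordinates, the series of $U(\Phi,f)$ is obtained, up to a factor $1+\sigma_1$ in the $v$ component, by inserting the series of $\Phi$ and $f$. Thus Lemma \ref{pdo} holds in these norms when $R_0$ is large.

\item[(N2)] For $s\le t$, the $n$-th weight of $|\cdot|$ at time $t$ is at most $(s/t)^{\kappa|n|/2}$ times its value at time $s$. So the norms weaken as time increases. If $ZF(s)$ is measured with the weights of time $t$, and $F(s)$ with those of time $s$, then
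$$|ZF(s)|_X\lesssim s^\kappa\Big(\frac t{t-s}\Big)^{1+\kappa}|F(s)|_X .$$

\item[(N3)] Let $\Omega=t^{1-\alpha+2\kappa}$. If $a_n\|F_n\|_X\lesssim t^Ce^{\kappa|n|/8}$, then splitting the sum at $|n|=2N$ gives
$$|ZF|_X\lesssim\Omega|F|_X+t^{-10}.$$

\item[(N4)] Suppose that $a_n\|F_n\|$ and $a_n\|G_n\|$ are $O((t+|n|)^C)$. In $[FG]$, the terms $F_kG_l$ with $|k+l|\le N/2$, or with $|k|,|l|>J$, contribute $O(t^{-10})$. This follows from $a_{k+l}=a_ka_l\binom{|k+l|}{|k|}^{-\kappa}$, for $J$ large. The other terms are bounded by $C_J(|F|\,[G]+[F]\,|G|)$, in any pairs of spaces for which the product is bounded. The same holds when $F$ is operator valued.
\end{itemize}

\subsection{The chart and the bootstrap assumptions}

We use a chart $\Phi(t)$ with the symmetry of $\Phi_*$. Let
$$f=\rho\circ\Phi,\quad h=f-f_*,\quad\tilde u=U(\Phi,f)-D,\quad\zeta=(\mathrm d\Phi)^{-1}\partial_t\Phi,\quad b=\tilde u-\zeta .$$
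The equation becomes
\begin{equation}\label{feq}
(\partial_t+D)f=-b\cdot\nabla f .
\end{equation}
We write $f=f_e+f_o$ for the even and odd parts, and $\tilde u=\beta+w$, where $w=Kf_o$ and $\beta$ is reversible. The symbol $\div$ is the Euclidean divergence. Thus $\div\tilde u=\div\beta=-\div D$ depends only on the chart.

Let $T_l=10^lT_0$. We denote by $\mathcal M_l$ the time average over $[T_l,2T_l]$ against a fixed Gevrey bump function of $t/T_l$. Let $\vartheta$ be a Gevrey function which equals $0$ on $(-\infty,5]$ and $1$ on $[10,\infty)$. We set $\Phi=\Phi_0=\Phi_*$ for $t\le5T_0$, and
$$\Phi(t)=\Phi_l+\vartheta(t/T_l)\,\mathrm d\Phi_l\,\xi_l\quad\text{on }[T_l,50T_l],\qquad\Phi_{l+1}=\Phi_l+\mathrm d\Phi_l\,\xi_l .$$
Here $\xi_l$ is the vector field, commuting with $\iota$ and with $\langle\xi_l^\phi\rangle=0$, which solves
\begin{equation}\label{homol}
[D,\xi_l]=v\partial_\theta\xi_l-\xi_l^v\,\partial_\theta=\mathcal M_l\beta .
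\end{equation}
It exists because $\beta^v$ and $\beta^\phi$ are odd: one takes $\langle\xi_l^v\rangle=-\langle\mathcal M_l\beta^\theta\rangle$ and integrates in $\theta$. The chart at time $t$ depends only on the solution before time $t/2$.

The bootstrap assumptions, on an interval $[T_0-1,T]$, are that $h$ is supported in $\A'$ and that
\begin{equation}\label{H}
\|h\|_\infty+\|Zh\|_\infty\le\eps,\qquad\|\tilde u\|_0\le\sqrt\eps\,t^{-2}.
\end{equation}

\begin{lemme}\label{early}
On $[1,5T_0]$ we have $\sum_na_n\|h_n\|_{L^2}\le C(T_0)\varepsilon_1$. In particular the left-hand sides of \eqref{H} are at most $C(T_0)\varepsilon_1$ there.
\end{lemme}

\begin{proof}
At $t=1$, divide the space-time Taylor coefficients of $h$ of order $j$ by $(j!)^\kappa$. By \eqref{feq} and (N1), their norms obey the majorant inequalities of the Cauchy--Kovalevskaya theorem. Hence $E=\sum a_n\|h_n\|_{L^2}$ is $O(\varepsilon_1)$ at $t=1$, if $R_0$ is large.

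Truncate the sums at an arbitrary order, and let $E_1=\sum|n|a_n\|h_n\|_{L^2}$. We have $\sum a_n\|b_n\|_{L^\infty}\lesssim E+\varepsilon_1$ and $\div b=0$. The $L^2$ estimate for the coefficients of \eqref{feq}, with \eqref{comm} and $k!\,(j-k+1)!\le j!$ for $1\le k\le j$, gives
$$E'+\frac\kappa tE_1\le C(T_0)(E+\varepsilon_1)(1+E+E_1).$$
Gronwall's lemma concludes.
\end{proof}

From now on we assume \eqref{H}. For $t\in[4.5T_l,50T_l]$ we set $\bar f=\mathcal M_l\langle f\rangle$.

\begin{lemme}\label{chart}
For such $t$, with the weights $a_n(4T_l)$, with values in $C^{j_0}$, and after applying up to ten fields $Z$,
\begin{equation}\label{chart1}
\begin{gathered}
\Phi-\Phi_*=O(T_0^{-1}),\qquad\Phi-\Phi_l=O(t^{-2+}),\qquad\div b=O(t^{-2+}),\qquad\bar f=O(t^{0+}),\\
\zeta=O(t^{-3+}),\qquad\zeta=\partial_t\big(\vartheta(t/T_l)\big)\xi_l+O(t^{-5+}).
\end{gathered}
\end{equation}
Moreover, with $Y=\partial_v+t\partial_\theta$,
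\begin{gather}
\|\tilde u\|_2\lesssim1,\qquad\|\tilde u\|_1\lesssim t^{-1},\qquad|(b,Zb)|_{L^\infty}\lesssim t^{-3/2},\qquad|(b^v,Zb^v)|_{L^\infty}\lesssim\sqrt\eps\,t^{-2},\label{chart2}\\
\|b\cdot\nabla f\|_0\lesssim\eps/t,\qquad\|b\cdot\nabla f\|_{-1}\lesssim t^{-2+},\qquad\|Yh\|_0\lesssim\eps,\label{chart3}\\
\|f_{\neq}\|_{-1}\lesssim\eps/t,\qquad\|f-\bar f\|_{-1}\lesssim t^{-1+}.\label{chart4}
\end{gather}
\end{lemme}

\begin{proof}
Changing variables in the time integral shows that the series of $\mathcal M_lF$ is $1+\sigma_1$ times the integral of the series of the bump times $F$. On functions independent of time, the fields $Z$ span all the derivatives. So nine derivatives of $\mathcal M_lF$ are controlled without loss by $\|F\|_0$. For $s\le2T_l$, the weights of $|\cdot|$ are at least $a_n(2\sqrt e\,T_l)$, and $2\sqrt e<4$. So each further derivative costs $CT_l^\kappa$ with the weights $a_n(4T_l)$. In the same way, one more derivative of $\Phi_l$ costs $CT_l^\kappa$ when we pass from $a_n(4T_{l-1})$ to $a_n(4T_l)$. For the chart $\Phi_l$ we have $\div D=-\div\mathcal M_l\tilde u$. This gives \eqref{chart1} by induction on $l$.

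The function $Z\div\tilde u$ involves only three derivatives of $\xi_l$ and $\mathcal M_l\tilde u$. So $\div\tilde u$ and $Z\div\tilde u$ are $O(\sqrt\eps\,t^{-2})$ in $|\cdot|_{L^p}$, without loss. Now $\partial_v\tilde u^v$ is a combination of $\div\tilde u$, $\tilde u$, $\partial_\theta\tilde u$ and $\partial_\phi\tilde u$. Sobolev's embedding gives the last bound in \eqref{chart2}. The others follow from Lemma \ref{pdo} and interpolation.

By \eqref{comm}, $\|\nabla f\|_\infty\lesssim\eps t$. Then \eqref{chart3} follows from the identities $b\cdot\nabla h=\div(bh)-h\div b$ and $vYh=-t\,b\cdot\nabla f-Sh$. If $\langle G\rangle=0$, we have
\begin{equation}\label{ibp}
tG=(Y-\partial_v)\partial_\theta^{-1}G,\qquad\text{so that}\qquad\|G\|_{-1}\lesssim t^{-1}(\|G\|_0+\|YG\|_0).
\end{equation}
Together with $\partial_t\langle f\rangle=-\langle b\cdot\nabla f\rangle$, this gives \eqref{chart4}.
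\end{proof}

The bounds which do not involve $\bar f$ also hold on $[T_0-1,5T_0]$, where $\Phi=\Phi_*$. By \eqref{chart2}, the coordinate $v$ of a particle changes by $O(\sqrt\eps)$ in total. This improves the assumption on the support.

Since $4T_l\le0.9\,t$, the functions in \eqref{chart1} are $O(t^{-10})$ in the norms $[\cdot]$. So are the operators built from them by (N1).

\subsection{The linearised operator}

Let $\lambda_0=\frac12\min I$ and $\mathsf e=\partial_3\rho_*$. For $0<|\lambda|\le\lambda_0$, the operator $\lambda+D$ is invertible on every Sobolev space. So $\lambda-L$ is Fredholm of index zero, and its kernel consists of smooth functions. It is invertible, by (S1) and because the reflection changes $L$ into $-L$.

Let $P$ be the Riesz projection for the circle $|\lambda|=\lambda_0$. Let $\mathcal R$ be the reduced inverse, so that $\mathcal RL=1-P$ and $\mathcal RP=0$. The operator $P$ preserves parity, and $P-\langle\cdot\rangle$ gains two derivatives. So the odd part of its range is a finite-dimensional space of smooth functions, on which $L^2$ is nilpotent. By (S2),
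\begin{equation}\label{oddP}
Pg\in\mathbb C\,\mathsf e\qquad\text{for every odd }g .
\end{equation}

Let $\bar L=-D+\bar{\mathcal K}$, where $\bar{\mathcal K}g=-(\partial_fU(\Phi_l,\bar f)g)\cdot\nabla\bar f$. We define $\bar L_\sigma$ by
$$\bar L_\sigma(g\circ\Gamma_\sigma)=(1+\sigma_1)(\bar Lg)\circ\Gamma_\sigma .$$
Then $\bar L_\sigma=-D+\bar{\mathcal K}_\sigma$. As operators from $H^s$ to $H^{s+2}$, $-2\le s\le0$, the Taylor coefficients of $\bar{\mathcal K}_\sigma$ are $O(1/a_n)$, and $\bar{\mathcal K}-\mathcal K=O(\eps)$.

\begin{lemme}\label{semigroup}
Let $\nu=t^{-2\alpha}$. For $0\le s\le1/\nu$ and $|n|\le J$, the $n$-th Taylor coefficient of $e^{s\bar L_\sigma}$ has norm $O(\nu^{-10}/a_n)$ on $H^{-2}$.
\end{lemme}

\begin{proof}
We apply \eqref{GP} to the triangular operator induced by $\bar L_\sigma$ on polynomials of degree $J$ in $\sigma$, with the weights $a_n$. It suffices to show that the Taylor coefficients of $(\lambda-\bar L_\sigma)^{-1}$ are $O(\nu^{-5}/a_n)$ for $\Re\lambda\ge\nu$.

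Suppose $|\lambda|\ge\lambda_0$, and let $\mathsf R_0=(\lambda+D)^{-1}$ and $\mathsf R=(\lambda-\bar L)^{-1}$. By (S1), Lemma \ref{LAP} and the Fredholm alternative, $1-\mathcal K\mathsf R_0$ has a uniformly bounded inverse on $H^1$. So does $1-\bar{\mathcal K}\mathsf R_0$. Thus $\mathsf R$ is $O(1)$ from $H^1$ to $H^{-1}$. The operator $\mathsf R_0$ is $O(\nu^{-1})$ on $L^2$ and $O(\nu^{-3})$ on $H^{-2}$. By the identity $\mathsf R=\mathsf R_0+\mathsf R\bar{\mathcal K}\mathsf R_0$, the operator $\mathsf R$ is $O(\nu^{-1})$ from $L^2$ to $H^{-1}$, and $O(\nu^{-4})$ on $H^{-2}$. A Taylor coefficient is a sum of products of factors $\mathsf R$ separated by operators of order $-2$. The first factor to act costs $\nu^{-4}$, the second $\nu^{-1}$, and the others $O(1)$.

Suppose $|\lambda|\le\lambda_0$. On the circle $|\lambda|=\lambda_0$ the coefficients are $O(1/a_n)$, by perturbation. The operator $\bar L$ exchanges parities. By \eqref{oddP}, the odd part of the range of its Riesz projection $\bar P$ is spanned by $\bar P\partial_3\bar f$. On this line $\bar L^2$ is a scalar $\mu$. Translation invariance gives
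$$\bar L\partial_3\bar f=-\partial_3\big(U(\Phi_l,\bar f)-D\big)\cdot\nabla\bar f .$$
By \eqref{H} and \eqref{chart4}, this is $O(t^{-1+})$ in $H^{-2}$. So $|\mu|\lesssim t^{-1+}\ll\nu^2$.

We have $\bar L^3\bar P=\mu\bar L\bar P$, and $\bar L_\sigma$ is conjugate to $(1+\sigma_1)\bar L$ for small real $\sigma$. Hence
$$\lambda\big(\lambda^2-(1+\sigma_1)^2\mu\big)(\lambda-\bar L_\sigma)^{-1}$$
is holomorphic in the disc. The maximum principle bounds its Taylor coefficients by $O(1/a_n)$. Dividing by the polynomial costs $\nu^{-3}$.
\end{proof}

\subsection{Estimates of the high orders}

\begin{prop}\label{high}
For $t\in[T_0-1,T]$ we have $[f]_0\le1$.
\end{prop}

\begin{proof}
Up to $5T_0$ this follows from Lemma \ref{early}. We truncate $[\cdot]$ at an arbitrary order $N'\ge T+4J$ and argue by continuity. So we assume $[f]_0\le1$ up to a time $t\in[5T_l,50T_l]$. With \eqref{H}, this gives $a_n\|f_n\|_{L^2}\lesssim1$ for $|n|\le N'$. By \eqref{comm} and Sobolev's embedding, the coefficients of order at most $N'-J$ satisfy the hypothesis of (N4) in all the norms used below. No order above $N'$ will occur.

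We work at times $s\in[t-1/\nu,t]$, with $N$ frozen at its value at time $t$. Let $g=f-\bar f$, and
$$X_1=[f]_{-2},\qquad X_2=[f]_0/t .$$
By interpolation, $[f]_{-1}\lesssim t^{1/2}(X_1+X_2)$. By Lemma \ref{pdo} and (N4), up to errors $O(t^{-10})$, we have $[b]_0\lesssim X_1$ and $[b]_1\lesssim[f]_{-1}$.

\emph{Estimate of $X_2$.} We take the $n$-th coefficient of \eqref{feq} and perform the $L^2$ estimate. Up to harmless powers of $1+\sigma_1$, the right-hand side is a sum of terms $b_k\cdot\nabla f_{n-k}$.
\begin{itemize}
\item For $k=0$ we integrate by parts, which gives the rate $O(t^{-3/2})$.
\item For $1\le|k|\le J$ we use \eqref{comm} and \eqref{chart2}. These terms involve $f$ at orders at most $|n|$, and give the rate $O(\sqrt\eps\,|n|/t)$.
\item The terms with $|n-k|\le J$ contribute $O(t[b]_0)$. The remaining ones are negligible by (N4).
\end{itemize}
Since $\partial_sa_n=-\kappa|n|a_n/s$, the first two groups are absorbed if $\eps$ is small. The orders $|n|\le N/2$ are negligible. With $\omega=\kappa N/(4t)$ we obtain
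\begin{equation}\label{X2}
X_2'+\omega X_2\lesssim X_1+t^{-9}.
\end{equation}

\emph{Estimate of $X_1$.} We have $\partial_sg=\bar Lg+\mathcal N$, with
$$\mathcal N=-\div(bg)+g\div b-\big(b-\partial_fU(\Phi_l,\bar f)g\big)\cdot\nabla\bar f .$$
The last bracket is the sum of $U(\Phi,\bar f)-D-\zeta$, of $(\partial_fU(\Phi,\bar f)-\partial_fU(\Phi_l,\bar f))g$, and of $U_2(g,g)$. The product maps $H^1\times W^{-1,p}$ to $H^{-1}$. So (N4) and Lemma \ref{chart} give
$$[\mathcal N]_{-2}\lesssim t^{-3/2}[f]_0+\|g\|_{-1}[f]_{-1}+t^{-9}\lesssim t^{-1/2+}(X_1+X_2)+t^{-9}.$$

We write Duhamel's formula for the series of $g$, replacing $e^{s\bar L_\sigma}$ by its Taylor polynomial of degree $J$. The error consists of products of coefficients of this polynomial with coefficients of $\bar{\mathcal K}_\sigma$, of total order larger than $J$, acting on $g$. It is negligible by (N4) and the remark following Lemma \ref{chart}. With $t_1=t-1/\nu$, Lemma \ref{semigroup} and the decay of the weights give
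\begin{equation}\label{X1}
X_1(s)\lesssim\nu^{-10}\Big(e^{-\omega(s-t_1)}X_1(t_1)+t^{-1/2+}\int_{t_1}^se^{-\omega(s-s')}(X_1+X_2)\,ds'\Big)+t^{-8}.
\end{equation}

\emph{Conclusion.} We integrate \eqref{X2}, insert the result in \eqref{X1}, and take the supremum with the weight $e^{\omega(s-t_1)}$. Since $\nu^{-12}t^{-1/2+}\ll1$, the integral term is absorbed. Since $\omega/\nu=\kappa t^\alpha/4$, we find $(X_1+X_2)(t)\lesssim t^{-7}$. Thus $[f]_0\le1/2$ at time $t$. This closes the continuity argument, uniformly in $N'$.
\end{proof}

By Proposition \ref{high}, (N3) applies to $f$, to its derivatives, and to all the quantities built from them below. We omit the errors $t^{-10}$. With \eqref{comm} and the Gagliardo--Nirenberg inequality we get
\begin{equation}\label{bern}
\|\partial_tF\|_{s-1}\lesssim t^{-1}\big(\Omega\|F\|_{s-1}+\|F\|_s\big),\qquad\|\nabla F\|_s\lesssim t\Omega\|F\|_s,\qquad\|F\|_\infty\lesssim t^{6/p}\|F\|_0 .
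\end{equation}
In particular, since $Df_{\neq}=-\partial_tf_{\neq}-(b\cdot\nabla f)_{\neq}$,
\begin{equation}\label{fm2}
\|f_{\neq}\|_{-2}\lesssim\Omega\,t^{-2}.
\end{equation}

\subsection{Decay of the velocity}

The filaments created by phase mixing carry a mean flux of size $t^{-2}$. The next lemma shows that its leading part is reversible. This is why it produces no drift across the streamlines at that order.

\begin{lemme}\label{flux}
Let $\mathcal E=\langle f_{\neq}\,\partial_\theta^{-2}f_{\neq}\rangle$. Then
$$\|\tilde u\cdot\nabla f_{\neq}-t^{-2}\div(\mathcal E\mathbf k)\|_{-2}\lesssim\eps t^{-3},\qquad\|\mathcal E\|_0+t\|\partial_t\mathcal E\|_0\lesssim\eps,$$
and $\div(\mathcal E\mathbf k)$ is odd.
\end{lemme}

\begin{proof}
Let $G_j=\partial_\theta^{-j}f_{\neq}$, so that $\|G_j\|_\infty+\|YG_j\|_0\lesssim\eps$. By \eqref{ibp} and the embedding $L^{p/2}\subset W^{-1,p}$, for any $V$,
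\begin{equation}\label{ibp2}
\|VG_j-t^{-1}(\partial_vV)G_{j+1}\|_{-1}\lesssim\eps t^{-1}\|V\|_0 .
\end{equation}
By \eqref{symbol} and $\partial_v\langle h\rangle=\langle Yh\rangle$, we have $\partial_v^2\tilde u=\mathbf kf_{\neq}+V_0$, with $\|V_0\|_1\lesssim1$. We apply \eqref{ibp2} successively to $V=\tilde u$, $\partial_v\tilde u$ and $V_0$. Up to errors $O(\eps t^{-3})$ in $\|\cdot\|_{-1}$,
$$\tilde uf_{\neq}\equiv t^{-1}(\partial_v\tilde u)G_1\equiv t^{-2}(\partial_v^2\tilde u)G_2\equiv t^{-2}\mathbf k\,G_0G_2\equiv t^{-2}\mathbf k\,\mathcal E .$$
The last step is \eqref{ibp} for $(G_0G_2)_{\neq}$. We now take the divergence. The term $f_{\neq}\div\tilde u$ is $O(\Omega t^{-4+})$ by \eqref{fm2}.

The bound on $\partial_t\mathcal E=\langle(\partial_t+D)(G_0G_2)\rangle$ follows from \eqref{chart3}. Finally $\mathcal E$ is even and $\mathbf k$ is reversible, so $\div(\mathcal E\mathbf k)$ is odd.
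\end{proof}

A dot now denotes the time derivative at a fixed point of $\R^3$. For functions, $\dot F=\partial_tF-\zeta\cdot\nabla F$. For vector fields, $\dot X=\partial_tX-[\zeta,X]$.

\begin{prop}\label{slow}
In the norm $\|\cdot\|_{-2}$ we have $f_o=O(\eps t^{-2})$, and
\begin{equation}\label{total}
(\dot f_e,f_o,\dot c)=\partial_t\Psi+O(\eps t^{-3}),\qquad\text{with}\quad\Psi=(\Psi_1,\Psi_2,\Psi_3)=O(\eps t^{-2}).
\end{equation}
\end{prop}

\begin{proof}
Below, each $r_i$ is $O(\eps t^{-3})$ in $\|\cdot\|_{-2}$. Let $L_tg=-Dg-Kg\cdot\nabla\langle f\rangle$. By Lemma \ref{flux}, the even and odd parts of $\dot f=-Df-\tilde u\cdot\nabla f$ are
$$\dot f_e=L_tf_o+r_1,\qquad\dot f_o+r_2=-Df_e-\beta\cdot\nabla\langle f\rangle-t^{-2}\div(\mathcal E\mathbf k).$$
We apply the dot to the second equation and use $\dot\beta=K\dot f_e+\dot ce_3-\dot D$. The right-hand side becomes $L_t\dot f_e-\dot c\,\partial_3\langle f\rangle$, minus
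$$\dot D\cdot\nabla(f_e)_{\neq}+\beta\cdot\nabla\langle f\rangle^{\displaystyle\cdot}+\big(t^{-2}\div(\mathcal E\mathbf k)\big)^{\displaystyle\cdot}.$$
The first term is $O(t^{-4+})$, because $\dot D=-[\zeta,D]$. The second is $O(\eps t^{-3})$: we write it in divergence form, and use that $\langle f\rangle^{\displaystyle\cdot}$ is $O(\eps/t)$ in $\|\cdot\|_0$ and $O(t^{-2+})$ in $\|\cdot\|_{-1}$. The third is $O(\eps t^{-3})$ by Lemma \ref{flux}. On the left-hand side we may replace the dots by $\partial_t$, since $f_o$ and $\dot f_o+r_2$ are $O(\Omega/t)$ in $\|\cdot\|_{-1}$.

Define
$$\mathcal T(g_1,g_2,\gamma)=\Big(g_1-L_tg_2,\ \ L_tg_1-\gamma\,\partial_3\langle f\rangle,\ \ \int x_3g_2\,dx\Big).$$
We have obtained
\begin{equation}\label{Teq}
\mathcal T(\dot f_e,f_o,\dot c)=(r_1,\ \partial_tQ+r_3,\ 0),\qquad Q=\partial_tf_o+r_4 .
\end{equation}

Let $\mathcal T_*$ be the same operator for $(\Phi_*,f_*)$. Suppose that $\mathcal T_*(g_1,g_2,\gamma)=(F_1,F_2,F_3)$, with $g_1$ even and $g_2$ odd. Then $F_1=g_1-Lg_2$ and $F_2\in Lg_1+\mathbb C\,\mathsf e$. By \eqref{oddP}, $PLg_2=0$. Hence
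$$g_1=PF_1+\mathcal RF_2,\qquad(1-P)g_2=\mathcal R(g_1-F_1).$$
Next, $Pg_2\in\mathbb C\,\mathsf e$ is determined by $F_3$, because $\int x_3\mathsf e\ne0$. Finally $\gamma$ is found by applying $P$ to the second component.

These formulas define an operator $\mathcal I_*$, which is a left inverse of $\mathcal T_*$ on triples of this parity. It is bounded for $\|\cdot\|_{-2}$. Indeed $P$, $LP$ and $\mathcal R$ are integrals of the resolvent over $|\lambda|=\lambda_0$. The conjugate of the resolvent by $\Gamma_\sigma$ is $(1+\sigma_1)((1+\sigma_1)\lambda+D-\mathcal K_\sigma)^{-1}$, to which (N1) applies.

Writing $Kg\cdot\nabla\langle h\rangle=\div(\langle h\rangle Kg)$, we see that $\mathcal T-\mathcal T_*=O(\eps)$ and $\partial_t\mathcal T=O(\eps/t)$ as bounded operators. So $\mathcal I=(1+\mathcal I_*(\mathcal T-\mathcal T_*))^{-1}\mathcal I_*$ is a bounded left inverse of $\mathcal T$, with $\partial_t\mathcal I=O(1/t)$. The Neumann series also converges with the weights $e^{-\kappa|n|/16}a_n$, so (N3) remains applicable.

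By \eqref{Teq} and (N3), $\|f_o\|_{-2}\lesssim\|\partial_t^2f_o\|_{-2}+\eps t^{-2}$. By \eqref{bern}, applied twice,
$$\|\partial_t^2f_o\|_{-2}\lesssim t^{-2}\big(\Omega^2\|f_o\|_{-2}+\Omega\|f_o\|_{-1}+\|f_o\|_0\big)\lesssim(\Omega/t)^2\|f_o\|_{-2}+\eps t^{-2}.$$
Thus $f_o$ and $\partial_t^2f_o$ are $O(\eps t^{-2})$. So is $\partial_tf_o$, by Taylor's formula on $[t-1,t]$ and (N2). It remains to take $\Psi=\mathcal I(0,Q,0)$.
\end{proof}

We can now improve the second assumption in \eqref{H}. First, $\|w\|_0\lesssim\|f_o\|_{-2}\lesssim\eps t^{-2}$. Secondly,
$$\partial_t\beta=K\dot f_e+\dot ce_3+[\zeta,D]+[\zeta,\beta].$$
By \eqref{total}, \eqref{homol} and Lemma \ref{chart}, in the norm $\|\cdot\|_0$ and on $[T_l,50T_l]$,
$$\partial_t\big(\beta+\vartheta(t/T_l)\mathcal M_l\beta-K\Psi_1-\Psi_3e_3\big)=O(\eps t^{-3}).$$
We integrate from $s\in[T_l,2T_l]$ to $t\in[2T_l,50T_l]$, using (N2), and average in $s$. This gives
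$$\beta(t)=\big(1-\vartheta(t/T_l)\big)\mathcal M_l\beta+O(\eps t^{-2}).$$
The first term vanishes for $t\ge T_{l+1}$, so that $\mathcal M_{l+1}\beta=O(\eps T_l^{-2})$. The average $\mathcal M_0\beta$ is controlled by Lemma \ref{early}. Therefore
\begin{equation}\label{H2}
\|\tilde u\|_0\le C\eps t^{-2}\le\tfrac12\sqrt\eps\,t^{-2}.
\end{equation}

\subsection{Estimate of the density}

The term $b^v\partial_vf$ in \eqref{feq} has size $1/t$, which is not integrable. We remove it by a normal form.

Let $X$ be a vector field with $\|X\|_0\lesssim t^{-2}$ and $\|\div X\|_0\lesssim\Omega t^{-2}$. By (N3), $\|\partial_vX^v\|_0\lesssim\Omega t^{-2}$. Then \eqref{comm} gives $\|\partial_tX^v\|_0\lesssim\Omega t^{-3}$. We apply this to $X=\beta$ and to $X=K\Psi_2$. Since $w=\partial_t(K\Psi_2)+O(t^{-3})$ by \eqref{total}, we get
$$\|\partial_t\beta^v\|_0+\|b^v-\beta^v\|_0\lesssim\Omega t^{-3}.$$

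As $\beta^v$ is odd, we can set $\chi=v^{-1}\partial_\theta^{-1}\beta^v$ and $\tilde h=h+\chi\,\partial_vf$. Then
$$(\partial_t+D)\tilde h=(\beta^v-b^v+\partial_t\chi)\partial_vf-(b^\theta+\chi)\partial_\theta f-b^\phi\partial_\phi f-\chi\,\partial_v(b\cdot\nabla f).$$
By \eqref{bern}, the right-hand side is $O(\Omega t^{-2+12/p})$ in $\|\cdot\|_\infty$. Hence
$$\|(\partial_t+D)\tilde h\|_\infty\lesssim t^{-1-\alpha/2},\qquad\|\tilde h-h\|_\infty+\|Z(\tilde h-h)\|_\infty\lesssim t^{-\alpha/2}.$$

We integrate along $\partial_t+D$, using \eqref{comm}. The commutator of $\partial_t+D$ with any $Z$ is $0$ or $\partial_t+D$. We recover the one missing derivative by (N2) for $s\le t-1$, and by (N3) for $s\ge t-1$. This yields
\begin{align}
\|h\|_\infty+\|Zh\|_\infty&\lesssim C(T_0)\varepsilon_1+T_0^{-\alpha/2}+\int_{T_0}^{t-1}s^{-1-\alpha/2+\kappa}\Big(\frac t{t-s}\Big)^{1+\kappa}ds\notag\\
&\lesssim C(T_0)\varepsilon_1+T_0^{-\alpha/4}.\label{H1}
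\end{align}
By the choice of $T_0$ and $\varepsilon_1$, the left-hand side is at most $\eps/2$.

\subsection{Conclusion of the proof of Theorem \ref{nonlinear}}

The bounds \eqref{H2} and \eqref{H1} strictly improve \eqref{H} on $[T_0-1,T]$. Near the time $T$, the proof of Proposition \ref{high} uses only finitely many terms of the sums in \eqref{H}, since the chart is determined by earlier times. These terms are continuous in time, so the proposition holds slightly beyond $T$. The sums in \eqref{H} then converge uniformly near $T$, and are continuous there. Hence \eqref{H} holds for all times. With \eqref{chart1} and the bound on the support, this proves the first assertion.

We now keep only the coefficient $n=0$. By the proof of Lemma \ref{chart}, $\|\xi_l\|_{C^3}\lesssim\sqrt\eps\,T_l^{-2}$. So $\Phi(t)=\Phi_\infty+O(\sqrt\eps\,t^{-2})$ in $C^3$, and $\zeta=O(\sqrt\eps\,t^{-3})$ in $C^2$. Integrating \eqref{total}, and using the bound on $f_o$, we find limits $f_\infty$ and $c_\infty$ such that
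$$\|f(t)-f_\infty\|_{H^{-2}}+|c(t)-c_\infty|\lesssim\sqrt\eps\,t^{-2}.$$
The function $f_\infty$ is the limit of the averages $\mathcal M_l\langle f\rangle$. It is therefore independent of $\theta$, and $\|f_\infty-f_*\|_{C^2}\lesssim\eps$. Since $\tilde u\to0$, we have $U(\Phi_\infty,f_\infty)=D$. Thus $\rho_\infty=f_\infty\circ\Phi_\infty^{-1}$ is a travelling wave of speed $c_\infty$, and $\rho(t)-\rho_\infty=O(\sqrt\eps\,t^{-2})$ in $H^{-2}(\R^3)$.

This difference has zero mean and uniformly bounded support, so its image by $K$ obeys the same bound in $L^2(\R^3)$. Finally $z'=-c$, and Lemma \ref{early} covers the times $t\le T_0$. Since $\eps$ can be taken arbitrarily small, this concludes the proof of Theorem \ref{nonlinear}, and hence of Theorem \ref{main}. \qed

\end{document}
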